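\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\Gamma}
\newcommand{\1}{\mathbf 1}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The Bethe--Sommerfeld conjecture and high energy trace asymptotics for periodic magnetic fields with non-zero flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Schr\"odinger operators with a smooth periodic magnetic field and a smooth periodic potential, allowing the field to have non-zero flux. In dimension three, the spectrum is shown to contain a half-line whenever the mean field is parallel to a lattice vector. This covers all fields with rational flux. In dimension two with rational flux, the same is proved for an open dense set of fields, which includes every non-constant trigonometric polynomial, and an exceptional non-constant field is exhibited. The proof rests on a high energy formula for the trace of the Fermi projection composed with a magnetic translation.
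\end{abstract}

\section{Introduction and Main Results}

\textbf{1. Introduction.}
Let $d=2$ or $3$, and let $\G\subset\R^d$ be a lattice with cell $\Omega$. Consider the self-adjoint operator
$$
H=\sum_{j=1}^d D_j^2+V,\qquad D_j=-i\frac{\partial}{\partial x_j}-A_j,\qquad A(x)=\tfrac12\bar b(x,\cdot)+a(x),
$$
in $L^2(\R^d)$. Here $\bar b$ is a constant real two-form, and the one-form $a$ and the function $V$ are real, smooth and $\G$-periodic. The magnetic field $b=dA$ is then an arbitrary smooth periodic closed two-form, and $\bar b$ is its mean value. The flux is called \emph{rational} if $\bar b(m,n)\in2\pi\mathbb Q$ for all $m,n\in\G$. For $d=2$ we write $b=B(x)\,dx_1\wedge dx_2$.

The Bethe--Sommerfeld conjecture asserts that the spectrum of a multidimensional periodic operator has finitely many gaps, and so contains a half-line. For $b=0$ it was proved in \cite{PoS,DT} ($d=2$), in \cite{Sk} ($d=3$), in \cite{HM} ($d=4$) and in \cite{Pa} (all $d$). Magnetic fields with $\bar b=0$ were treated in \cite{Mo,Ka} for $d=2$ and in \cite{PS} for all $d$. For $\bar b\ne0$, the results we know concern a \emph{constant} field with \emph{rational} flux in dimension three: see \cite{GMC} and Elton \cite{El}. In dimension two, the Landau Hamiltonian shows that the conjecture cannot hold for every field.

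The purpose of this paper is to treat variable fields with $\bar b\neq0$. We start from an idea of Korotyaev and Pushnitski \cite{KP}. They observed that on a bounded set the projection onto a high Landau level is close to the free spectral density multiplied by a magnetic phase. Consequently its localisation has norm $O(E^{-1/2})$, and traces of $H$ can be computed by contour integration at high energy, however large the perturbation is. Their norm estimate extends to variable fields, where there are no Landau levels and no explicit kernels:

\begin{proposition}\label{p.local}
Let $\chi\in C_0^\infty(\R^d)$ be real and let $\Pi_E=\1_{[E-1,E+1]}(H)$. Then for $E\geq1$,
$$
\norm{\chi\Pi_E\chi}\leq CE^{-1/2},\qquad \Tr(\chi\Pi_E\chi)\leq CE^{(d-2)/2}.
$$
\end{proposition}

We will show that the magnetic phase, which does not affect these bounds, is what closes the gaps.

\textbf{2. Definition of the twisted counting functions $N_m$.}
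The magnetic translations
$$
(U_mu)(x)=e^{\frac i2\bar b(m,x)}u(x-m),\qquad m\in\G,
$$
commute with every $D_j$ and with $H$. They satisfy $U_mU_n=e^{i\bar b(m,n)}U_nU_m$. Let $\M$ be the von Neumann algebra of bounded operators commuting with all $U_m$. It carries the semifinite trace per unit volume (see \cite{BrS})
$$
\T(X)=\abs\Omega^{-1}\Tr(\1_\Omega X\1_\Omega).
$$
If $m$ belongs to the subgroup
$$
\G_0=\{m\in\G:\ \bar b(m,n)\in2\pi\Z\text{ for all }n\in\G\},
$$
then $U_m$ lies in the centre of $\M$. For such $m$ we set
$$
\mu_m(I)=\T(\1_I(H)U_m),\qquad N_m(E)=\mu_m((-\infty,E]).
$$
Thus $\mu_0$ is the density of states measure. We have $\abs{\mu_m}\leq\mu_0$, and Proposition~\ref{p.local} gives
\begin{equation}\label{dos}
\mu_0([\lambda,\lambda+1])\leq C(1+\abs\lambda)^{(d-2)/2},\qquad\lambda\in\R.
\end{equation}

Next, for $m\in\G_0$ put
\begin{equation}\label{Phi}
\Phi_m(x)=\bar b(m,x)-\int_0^1a(x+sm)\cdot m\,ds,\qquad
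c_m=\frac1{\abs\Omega}\int_\Omega e^{i\Phi_m(x)}dx.
\end{equation}
The function $e^{i\Phi_m}$ is periodic. It is the magnetic holonomy along the closed geodesic of $\R^d/\G$ through $x$ in the class $m$. Directly from \eqref{Phi},
\begin{equation}\label{dPhi}
\Phi_{jm}=j\Phi_m\quad(j\in\N),\qquad v\cdot\nabla\Phi_m(x)=\int_0^1b_{x+sm}(m,v)\,ds.
\end{equation}
In particular, $\Phi_m$ is constant in the direction $m$.

\textbf{3. Main results.}

\begin{theorem}\label{t.3d}
Let $d=3$, and suppose that $\bar b(m,\cdot)=0$ for some $m\in\G\setminus\{0\}$. Then $\sigma(H)$ contains a half-line.
\end{theorem}

The hypothesis says that the mean field vector is zero or parallel to a lattice vector. Its length is arbitrary. The hypothesis holds whenever the flux is rational, because a rational antisymmetric $3\times3$ matrix annihilates a non-zero integer vector.

\begin{theorem}\label{t.2d}
Let $d=2$ and let the flux be rational. Then $\sigma(H)$ contains a half-line, for every $V$, in each of the following cases:

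(i) the integral of $B$ over some closed geodesic of $\R^2/\G$ vanishes;

(ii) $B$ is a non-constant trigonometric polynomial;

(iii) $B$ belongs to a certain subset, open and dense in the uniform norm, of the smooth periodic functions with the given mean value.

\noindent
On the other hand, $\sigma(H)$ has infinitely many gaps in the following cases:

(iv) $B$ is a non-zero constant and $V$ is arbitrary;

(v) $V=0$ and $B$ is a certain non-constant, positive, real analytic function.
\end{theorem}

Both theorems follow from an asymptotic formula. Put $k=\sqrt E$, and let
$$
e_2(r;E)=\frac{kJ_1(kr)}{2\pi r},\qquad e_3(r;E)=\frac{\sin kr-kr\cos kr}{2\pi^2r^3}
$$
be the kernel of $\1_{(-\infty,E]}(-\Delta)$ at distance $r$.

\begin{theorem}\label{t.asym}
For every $m\in\G_0\setminus\{0\}$, as $E\to\infty$,
\begin{equation}\label{asym}
N_m(E)=c_m\,e_d(\abs m;E)+\begin{cases}O(1),&d=2,\\ o(E^{1/2}),&d=3.\end{cases}
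\end{equation}
\end{theorem}

\textbf{Remarks.}
(1) Theorem~\ref{t.3d} settles the conjecture in dimension three for all smooth fields to which Floquet--Bloch theory applies. Even for a constant field it goes beyond \cite{El}, since the flux may be irrational. On the other hand, \cite{El} requires less regularity of $V$.
(2) We prove nothing about irrational flux for $d=2$, or about the direction of the mean field being irrational for $d=3$.
(3) Statement (iv) is well known. It is included because, with (i) and (ii), it gives a complete answer for trigonometric polynomials with rational flux: there are infinitely many gaps exactly when $B$ is a non-zero constant. By (v), this fails for analytic fields.
(4) For $\bar b=0$, $N_m$ is a Fourier coefficient of the Bloch counting function. The use of such coefficients to exclude gaps is due to Dahlberg and Trubowitz \cite{DT}, and was combined with estimates of the density of states in \cite{Mo,HM}. Averaged holonomies occur as spectral invariants in \cite{Gu}. For weakly modulated fields, the oscillations in \eqref{asym} are known in physics as magnetic Weiss oscillations \cite{PV}.

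\textbf{4. The structure of the paper.}
In Section~\ref{s.gaps} we deduce Theorems~\ref{t.3d} and \ref{t.2d} from \eqref{dos} and Theorem~\ref{t.asym}. Section~\ref{s.local}, which is independent of the rest, contains the proof of Proposition~\ref{p.local}. In Section~\ref{s.asym}, a contour integral reduces Theorem~\ref{t.asym} to two lemmas on traces of the resolvent. The first is proved in Section~\ref{s.res} by showing that such a trace satisfies Bessel's equation with a small right hand side. The second is needed only for $d=3$ and is proved in Section~\ref{s.aver}.

\textbf{5. Notation.}
We write $R(z)=(H-z)^{-1}$ and choose $\Im\sqrt z>0$ for $z\notin[0,\infty)$. The operator and Hilbert--Schmidt norms are $\norm\cdot$ and $\norm\cdot_{S_2}$. We put $\norm X_p=\T(\abs X^p)^{1/p}$, and let $\M_p$ be the ideal of those $X\in\M$ for which this norm is finite. H\"older's inequality and cyclicity of $\T$ are used freely. For $X\in\M$ and bounded compactly supported $\chi$, one has $\norm{\chi X}_{S_2}\leq C\norm X_2$, while $\norm X_2=\abs\Omega^{-1/2}\norm{\1_\Omega X}_{S_2}$. By \eqref{dos}, $R(z)\in\M_2$.

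Commutator identities are understood on the Schwartz space, which is preserved by the resolvents of $H$ and of $v\cdot D$, $v\in\R^d$. Since $[D_j,D_l]=ib_{jl}$, the operators $F_j=[H,D_j]$ are of first order in $D$ with bounded coefficients. Constants do not depend on $E$.

\section{Proof of Theorems \ref{t.3d} and \ref{t.2d}}\label{s.gaps}

\textbf{1. Vanishing of $N_m$ in the gaps.}
For $\theta\in\R^d$ put $X_\theta=e^{-i\theta\cdot x}Xe^{i\theta\cdot x}$. This map preserves $\M$ and $\T$, and it multiplies $U_m$ by $e^{-i\theta\cdot m}$. Therefore
\begin{equation}\label{boost}
\T(X_\theta U_m)=e^{i\theta\cdot m}\T(XU_m),\qquad X\in\M_1,\quad m\in\G_0.
\end{equation}
As $H_\theta=H+2\theta\cdot D+\abs\theta^2$, for small $\theta$ we have
\begin{equation}\label{Rtheta}
R(z)_\theta=R(z)\bigl(1+(2\theta\cdot D+\abs\theta^2)R(z)\bigr)^{-1}.
\end{equation}
So $R(z)_\theta$ is smooth in $(z,\theta)$ in the norm of $\M_2$, and its square is smooth in the norm of $\M_1$.

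\begin{lemma}\label{l.gap}
If $E\notin\sigma(H)$, then $N_m(E)=0$ for all $m\in\G_0\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $P=\1_{(-\infty,E]}(H)$. Then $P=\frac1{2\pi i}\oint(z-E)R(z)^2dz$, where the contour surrounds the spectrum below $E$. Hence $P_\theta$ is smooth in $\M_1$. Let $\dot P$ be its derivative at $\theta=0$ in the direction $m$. From $P_\theta^2=P_\theta$ we get $\dot P=P\dot P+\dot PP$ and $P\dot PP=0$. Since $U_m$ is central, $\T(\dot PU_m)=2\T(P\dot PPU_m)=0$. By \eqref{boost}, the left side equals $i\abs m^2N_m(E)$.
\end{proof}

\textbf{2. A criterion.}
We call $e^{in\Phi_m}$ \emph{equidistributed} if it maps the normalised Lebesgue measure on $\Omega$ to the uniform measure on the circle. Equivalently, $c_{jm}=0$ for all $j\in n\N$. In that case
\begin{equation}\label{level}
\abs{\{x\in\Omega:\ \abs{\Phi_m(x)-c}<\varepsilon\}}\leq C\varepsilon\qquad\text{for all }c\in\R,\ \varepsilon>0.
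\end{equation}

\begin{lemma}\label{l.crit}
Let $m\in\G_0\setminus\{0\}$, and suppose that $e^{in\Phi_m}$ is not equidistributed for any $n\in\N$. Then for some $J\in\N$,
\begin{equation}\label{crit}
\min_{\alpha\in\R}\ \max_{1\leq j\leq J}\ \bigl\lvert c_{jm}\cos\bigl(j\alpha-\tfrac{(d+1)\pi}4\bigr)\bigr\rvert>0.
\end{equation}
Whenever \eqref{crit} holds, $\sigma(H)$ contains a half-line.
\end{lemma}

\begin{proof}
Fix $\alpha$. The cosine vanishes exactly when $j\alpha\equiv(d-1)\pi/4 \pmod\pi$. If this happens for $j=j_0$, then $j\alpha\equiv0\pmod\pi$ for all multiples $j$ of $4j_0$. So in all cases there is $n$ such that the cosine is non-zero for every $j\in n\N$. By assumption, $c_{jm}\neq0$ for one of these $j$. Continuity in $\alpha$ and compactness of $\R/2\pi\Z$ give \eqref{crit}.

For fixed $r>0$, with a constant $C_d>0$,
$$
e_d(r;E)=C_d\,r^{-(d+1)/2}k^{(d-1)/2}\Bigl(\cos\bigl(kr-\tfrac{(d+1)\pi}4\bigr)+O(k^{-1})\Bigr).
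$$
The remainder in \eqref{asym} is $o(k^{(d-1)/2})$. Thus \eqref{crit}, with $\alpha=k\abs m$, gives $\max_{j\leq J}\abs{N_{jm}(E)}\geq ck^{(d-1)/2}$ for all large $E$. By Lemma~\ref{l.gap}, all such $E$ belong to $\sigma(H)$.
\end{proof}

\textbf{3. Proof of Theorem \ref{t.3d}.}
Let $\bar b(m,\cdot)=0$. Then $m\in\G_0$, and $\Phi_m$ is a smooth real function on the two-dimensional torus $\R^3/(\G+\R m)$. By Lemma~\ref{l.crit}, it suffices to show that \eqref{level} fails.

Suppose first that $\Phi_m$ has a degenerate critical point, with critical value $c$. In suitable linear coordinates $(s,t)$ centred at that point,
$$
\abs{\Phi_m-c}\leq C(s^2+\abs s^3+\abs t^3).
$$
The set in \eqref{level} therefore has measure at least $c'\varepsilon^{5/6}$ for small $\varepsilon$.

Otherwise $\Phi_m$ is a Morse function on the torus, so it has a saddle point. Near that point $\Phi_m-c=st$ in Morse coordinates, and the measure is at least $c'\varepsilon\log(1/\varepsilon)$. In both cases \eqref{level} fails. \qed

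\textbf{4. Proof of Theorem \ref{t.2d} (i)--(iii).}
Since the flux is rational, $\G_0$ contains a non-zero multiple of every non-zero vector of $\G$.

(i) Take $m\in\G_0\setminus\{0\}$ parallel to the geodesic. By \eqref{dPhi}, $\Phi_m$ is a function of the transversal variable and has a critical point. The set in \eqref{level} then has measure at least $c'\varepsilon^{1/2}$ at the critical value, and Lemma~\ref{l.crit} applies.

(ii) Let $v\neq0$ be a frequency which occurs in $B$, and take $m\in\G_0\setminus\{0\}$ orthogonal to $v$. By \eqref{dPhi}, $\Phi_m(x)=f(v\cdot x)$, where $f'$ is a non-constant real trigonometric polynomial. It has period $T$, where $v\cdot\G=T\Z$. If $f'$ has a real zero, argue as in (i). Otherwise, replacing $m$ by $-m$ if necessary, assume that $f'>0$. Then $f(s+T)=f(s)+2\pi l$ with some $l\in\N$.

Let $g$ be the inverse function of $f$. If $e^{in\Phi_m}$ is equidistributed, a change of variables gives
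\begin{equation}\label{transfer}
\sum_{j=0}^{nl-1}g'(y+2\pi j/n)=\text{const}>0,\qquad y\in\R.
\end{equation}
We refute this by analytic continuation, in the spirit of \cite{DK}.

The entire function $f'$ has finitely many zeros modulo $T$. Also, $\abs{f'(s)}\to\infty$ as $\abs{\Im s}\to\infty$, uniformly in $\Re s$. So $f$ has finitely many critical values modulo $2\pi l$. Choose $y_0\in\R$ so that none of the numbers $y_0+2\pi j/n$ is the real part of a critical value.

Continue $g$ along the rays $y_0+2\pi j/n+it$, $t\geq0$, by solving $g'=1/f'(g)$. On each ray $f(g)$ stays at a positive distance from the critical values. Hence $g$ stays at a positive distance from the zeros of $f'$, and $\abs{f'(g)}$ is bounded below. So the continuation exists for all $t$.

Now $\Im f(g)=t$, whereas $\Im f$ is bounded in every horizontal strip. Therefore $\abs{\Im g}\to\infty$ and $g'=1/f'(g)\to0$ as $t\to\infty$. This contradicts \eqref{transfer}, and Lemma~\ref{l.crit} applies.

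(iii) By \eqref{dPhi}, $\abs{c_m}$ depends only on $B$, and continuously in the uniform norm. So the fields with the given mean which satisfy \eqref{crit} for some $m$ and $J$ form an open set. By the proof of (ii), this set contains all non-constant trigonometric polynomials with that mean. \qed

\textbf{5. Proof of Theorem \ref{t.2d} (iv), (v).}

(iv) We may assume that $B>0$ and that $V$ has mean zero. Let $P_n$ be the projection onto the Landau level $B(2n+1)$ of $H-V$. For $v\neq0$, $t=\abs v^2/2B$ and fixed $l\geq0$, the standard formula for the matrix elements gives
$$
\norm{P_{n+l}e^{iv\cdot x}P_n}=\Bigl(\frac{n!}{(n+l)!}\Bigr)^{1/2}t^{l/2}e^{-t/2}\abs{L_n^{(l)}(t)}=O(n^{-1/4}).
$$
Here we used the bound $L_n^{(l)}(t)=O(n^{l/2-1/4})$ for fixed $t>0$ \cite[Theorem 8.22.1]{Sz}.

Let $R_n=(H-V-2nB)^{-1}$. The levels whose numbers differ from $n$ by more than $l$ contribute $O(1/l)$ to $R_n$ in norm. Expanding $V$ in its absolutely convergent Fourier series, we obtain $\norm{R_nVR_n}\to0$. Hence $\norm{(VR_n)^2}<1$ and $2nB\notin\sigma(H)$ for large $n$. As $\sigma(H)$ is unbounded, there are infinitely many gaps.

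(v) Let $Y$ be the inverse function of $y\mapsto y+\frac12\sin y$, and take $B=Y'(x_1)$, $\G=2\pi\Z\times\Z$. The flux through a cell is $2\pi$. In the gauge $(0,Y(x_1))$, $H$ is the direct integral of the operators
$$
h(\xi)=-\frac{d^2}{dx^2}+(Y(x)-\xi)^2,\qquad\xi\in\R.
$$
Put $p(x)=E-(Y(x)-\xi)^2$. Let $x_-<x_+$ be the zeros of $p$, and let $t$ be the distance from $x$ to the nearer of them. Uniformly in $\xi$, we have $\abs p\asymp t(k+t)$ and $\abs{p'}+\abs{p''}\leq C(k+t)$. Therefore
$$
\int_{t\geq Mk^{-1/3}}\abs p^{-1/4}\bigl\lvert(\abs p^{-1/4})''\bigr\rvert\,dx=O(M^{-3/2}+k^{-1/3}),\qquad M\geq1.
$$
This integral bounds the relative error of the Liouville--Green approximation to the solutions of $u''+pu=0$ and their derivatives in the region $t\geq Mk^{-1/3}$ \cite[Ch.~6, \S2]{Ol}. In the region $t\leq Mk^{-1/3}$, rescaled by $\abs{p'(x_\pm)}^{1/3}$, the equation converges to Airy's equation as $k\to\infty$.

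Let $k\to\infty$ and then $M\to\infty$. The solution decaying at $\pm\infty$ is then matched with the function $\mathrm{Ai}$ near $x_\pm$. At the midpoint of $[x_-,x_+]$ it is thus a cosine wave with phase $\abs{\int_x^{x_\pm}\sqrt p}-\pi/4+o(1)$. So, uniformly in $\xi$, the large eigenvalues $E$ of $h(\xi)$ obey the Bohr--Sommerfeld rule
$$
\int_{x_-}^{x_+}\sqrt p\,dx=\int_{-k}^k\sqrt{k^2-y^2}\,\bigl(1+\tfrac12\cos(y+\xi)\bigr)dy
=\tfrac\pi2\bigl(E+kJ_1(k)\cos\xi\bigr)\in\pi(\Z+\tfrac12)+o(1).
$$
Let $E_0$ be an even integer within distance $1$ of the square of a large zero of $J_1$. For $\abs{E-E_0}\leq1/2$ we have $kJ_1(k)=O(k^{-1/2})$, and the rule cannot be satisfied. Hence $E_0\notin\sigma(H)$. \qed

\section{Proof of Proposition \ref{p.local}}\label{s.local}

In place of the Laguerre asymptotics used in \cite{KP}, we use a positive commutator of the type introduced by Lavine \cite{La}. Put $\norm u_E=\norm{(H-E)u}+\norm u$.

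\begin{lemma}\label{l.comm}
For real $\chi\in C_0^\infty(\R^d)$, $E\geq1$ and $u$ in the domain of $H$,
\begin{equation}\label{comm}
\sum_j\norm{\chi D_ju}^2+E\norm{\chi u}^2\leq Ck\norm u_E^2.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to take $u\in C_0^\infty$. With $H_0=\sum_jD_j^2$, we have $\norm{(H_0-E)u}\leq C\norm u_E$ and $\norm{D_ju}\leq Ck\norm u_E$. Fix $j$, and let $\phi=\arctan x_j$ and $M=\phi D_j+D_j\phi$. Then
$$
i[H_0,M]=4D_j(1+x_j^2)^{-1}D_j+M_1,
$$
where $M_1$ is of first order in $D$ with bounded coefficients. Both $\abs{(M_1u,u)}$ and
$$
\abs{([H_0,M]u,u)}\leq2\norm{(H_0-E)u}\norm{Mu}
$$
are at most $Ck\norm u_E^2$. This gives the bound for $\norm{\chi D_ju}^2$. Finally, integration by parts yields
$$
E\norm{\chi u}^2=\Re(H_0u,\chi^2u)+O(\norm u_E^2)=\sum_j\norm{\chi D_ju}^2+O(k\norm u_E^2).\qedhere
$$
\end{proof}

\begin{lemma}\label{l.HS}
Fix $\chi$ as above and $\zeta\notin\R$. For every bounded function $q$ on $\R^d$ and $E\geq1$,
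\begin{equation}\label{HS}
\norm{q(-i\nabla)\chi R(E+\zeta)}_{S_2}^2\leq Ck\int_{\R^d}\frac{\abs{q(\xi)}^2\,d\xi}{(\abs\xi^2-E)^2+k^2}.
\end{equation}
This remains true after any fixed smooth change of gauge.
\end{lemma}

\begin{proof}
Let $\chi_1\in C_0^\infty$ be real and equal to $1$ near the support of $\chi$. The operator $-\Delta-H_0$ is of first order in $D$ with smooth coefficients. So \eqref{comm}, which is gauge invariant, gives
$$
\norm{(-\Delta-E-ik)\chi u}\leq C\Bigl(\norm u_E+\sum_j\norm{\chi_1D_ju}+k\norm{\chi_1u}\Bigr)\leq Ck^{1/2}\norm u_E.
$$
Also, $\norm{R(E+\zeta)f}_E\leq C\norm f$. Hence
$$
\chi R(E+\zeta)=(-\Delta-E-ik)^{-1}\chi_1X,\qquad\norm X\leq Ck^{1/2}.
$$
The squared Hilbert--Schmidt norm of $q(-i\nabla)(-\Delta-E-ik)^{-1}\chi_1$ is a constant multiple of the integral in \eqref{HS}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.local}]
For $u$ in the range of $\Pi_E$ we have $\norm u_E\leq2\norm u$, so the first bound follows from \eqref{comm}. For $q=1$ the integral in \eqref{HS} is $O(k^{d-3})$. Since $\Pi_E\leq2R(E+i)R(E+i)^*$, the second bound follows.
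\end{proof}

From \eqref{dos} and the spectral theorem we obtain, for large $E$, $\abs{z-E}\leq2k$ and $\abs{\Im z}\geq c>0$,
\begin{equation}\label{Rbounds}
\norm{R(z)}_2^2\leq\frac{Ck^{d-2}}{\abs{\Im z}},\qquad
\norm{D_jR(z)}+\norm{R(z)D_j}\leq\frac{Ck}{\abs{\Im z}}.
\end{equation}
The second bound also holds with $F_j$ in place of $D_j$.

\section{Proof of the asymptotic formula \eqref{asym}}\label{s.asym}

Fix $m\in\G_0\setminus\{0\}$. Let $\mu^0$ be the measure on $[0,\infty)$ with distribution function $e_d(\abs m;\cdot)$. Its density is bounded, being equal to
$$
\frac1{4\pi}J_0(\abs m\sqrt\lambda)\quad(d=2),\qquad \frac{\sin(\abs m\sqrt\lambda)}{4\pi^2\abs m}\quad(d=3).
$$
Put
$$
\nu=\mu_m-c_m\mu^0,\qquad W(z)=\int\frac{d\nu(\lambda)}{(\lambda-z)^2}.
$$
We have to estimate $\nu((-\infty,E])$. The following two lemmas are proved in Sections~\ref{s.res} and \ref{s.aver}.

\begin{lemma}\label{l.W}
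For all large $E$,
\begin{align}
\abs{W(z)}&\leq Ck^{(d-7)/2}e^{-\abs m\Im\sqrt z}+Ck^{-9},
&&\tfrac E2\leq\abs z\leq4E,\quad\Im\sqrt z\geq\tfrac14,\label{W1}\\
\abs{W(E+i\eta)}&\leq Ck^{(d-7)/2}+Ck^{d-2}\abs\eta^{-3},
&&1\leq\abs\eta\leq k.\label{W2}
\end{align}
\end{lemma}

\begin{lemma}\label{l.R3}
Let $d=3$. For each fixed $\zeta\notin\R$ and each $n\in\G_0$, including $n=0$,
$$
\T(R(E+\zeta)^3U_n)=o(k),\qquad E\to\infty.
$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t.asym}]
1. We use a variant of Pleijel's Tauberian argument \cite{Pl}. Fix $L\geq1$ and let $k>L$. Let $\gamma$ be the contour which goes from $E+iL$ up to $E+2iE$, follows the left half of the circle $\abs{z-E}=2E$, and then goes up from $E-2iE$ to $E-iL$. Closing $\gamma$ by a vertical segment and using the residue theorem, we find for $\lambda>-E$ that
$$
\frac1{2\pi i}\int_\gamma\frac{z-E}{(\lambda-z)^2}\,dz=\1_{(-\infty,E]}(\lambda)+\psi\Bigl(\frac{\lambda-E}L\Bigr).
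$$
Here
$$
\psi(u)=\frac1\pi\int_{-1}^1\frac{u\eta^2\,d\eta}{(u^2+\eta^2)^2}\quad(u\neq0),\qquad\psi(0)=-\tfrac12.
$$
Away from $0$, the function $\psi$ is odd and continuous, and $\abs{\psi(u)}\leq C(1+\abs u)^{-3}$ everywhere. For large $E$, integration against $\nu$ gives
$$
\nu((-\infty,E])=\frac1{2\pi i}\int_\gamma(z-E)W(z)\,dz-\int\psi\Bigl(\frac{\lambda-E}L\Bigr)d\nu(\lambda).
$$
On the part of $\gamma$ where $\abs{z-E}\geq k$, we have $E\leq\abs z\leq3E$ and $\Im\sqrt z\geq\abs{z-E}/4k$. By \eqref{W1}, this part contributes $O(k^{(d-3)/2})=O(1)$. By \eqref{W2}, the rest of $\gamma$ contributes $O(1+k^{d-2}/L)$. Also, $\mu^0$ contributes $O(L)$ to the last integral. Thus
\begin{equation}\label{taub}
\abs{\nu((-\infty,E])}\leq CL+\frac{Ck^{d-2}}L+\Bigl\lvert\int\psi\Bigl(\frac{\lambda-E}L\Bigr)d\mu_m(\lambda)\Bigr\rvert,
\end{equation}
with $C$ independent of $L$. For $d=2$, take $L=1$. By \eqref{dos} the last term is $O(1)$, which proves the theorem in this case.

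2. Let $d=3$. It suffices to show that the last term in \eqref{taub} is $o(k)$ for each fixed $L$. Consider the measures $\mu_n^E=k^{-1}\mu_n(E+\cdot)$ for $n=0$ and $n=m$. By \eqref{dos},
\begin{equation}\label{tail}
\abs{\mu_m^E}([u,u+1])\leq\mu_0^E([u,u+1])\leq C(1+\abs u^{1/2}/k).
\end{equation}
So every sequence $E\to\infty$ has a subsequence along which both converge vaguely. The limits $\bar\mu_n$ have uniformly bounded variation on unit intervals. By Lemma~\ref{l.R3} and \eqref{tail},
$$
\int(u-\zeta)^{-3}d\bar\mu_n(u)=0,\qquad\zeta\notin\R.
$$
Hence the convolution of $\bar\mu_n$ with any Poisson kernel is a bounded function with zero second derivative, that is, a constant. Therefore $\bar\mu_n$ is a multiple of the Lebesgue measure.

In particular, $\bar\mu_0$ has no atom at $0$. Since $\abs{\mu_m^E}\leq\mu_0^E$, the jump of $\psi$ does not prevent passage to the limit. Along the subsequence,
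$$
\int\psi(u/L)\,d\mu_m^E(u)\to\int\psi(u/L)\,d\bar\mu_m(u)=0,
$$
because $\psi$ is odd. This completes the proof.
\end{proof}

\section{Analytic properties of the resolvent}\label{s.res}

Let $G_n(r;z)$ be the kernel of $n!(-\Delta-z)^{-n-1}$ at distance $r$, so that $G_{n+1}=\partial_zG_n$. Then
$$
W(z)=\tau(z)-c_mG_1(\abs m;z),\qquad\tau(z)=\T(R(z)^2U_m).
$$
The kernel $G_0$ equals $\frac i4H_0^{(1)}(r\sqrt z)$ for $d=2$ and $e^{ir\sqrt z}/4\pi r$ for $d=3$. For $n\geq1$ the kernels are continuous and satisfy (see \cite[\S17.4]{Ho})
\begin{equation}\label{Gn}
(-\Delta-z)G_n=nG_{n-1},\qquad\nabla G_n=-\tfrac12x\,G_{n-1}.
\end{equation}
The explicit formulae and the asymptotics of the Hankel functions give
\begin{equation}\label{Gbound}
\abs{G_n(r;z)}\leq C_n\abs z^{(d-3-2n)/4}(1+r)^ne^{-r\Im\sqrt z},\qquad n\geq1,\quad\abs z\geq1.
\end{equation}

\textbf{1. Proof of \eqref{W1}.}
We use Hadamard's parametrix with the magnetic phase factored out, as in \cite{CN}. Let
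$$
\varphi(x,y)=\int_0^1A(y+s(x-y))\cdot(x-y)\,ds.
$$
As an operator in $x$, $H^y=e^{-i\varphi(\cdot,y)}He^{i\varphi(\cdot,y)}$ equals $(-i\nabla-A^y)^2+V$, where
$$
A^y(x)=\int_0^1s\,b_{y+s(x-y)}(x-y,\cdot)\,ds.
$$
Note that $A^y(x)\cdot(x-y)=0$, so $A^y\cdot\nabla$ annihilates functions of $\abs{x-y}$. Define $h_0=1$ and
$$
h_n(x,y)=-\int_0^1s^{n-1}(H^yh_{n-1})(y+s(x-y),y)\,ds.
$$
Then $nh_n+(x-y)\cdot\nabla h_n=-H^yh_{n-1}$. The $h_n$ are invariant under simultaneous lattice shifts of $x$ and $y$. They and their derivatives are bounded by polynomials in $\abs{x-y}$.

By \eqref{Gn}, we have $(H^y-z)G_0=\delta_y+(H^y1)G_0$ and
$$
(H^y-z)(h_nG_n)=(H^yh_n)G_n-(H^yh_{n-1})G_{n-1},\qquad n\geq1.
$$
Let $S(z),K(z)\in\M$ be the operators with the kernels
$$
e^{i\varphi}\sum_{n=0}^{10}h_nG_n\qquad\text{and}\qquad e^{i\varphi}(H^yh_{10})G_{10}.
$$
Summing the above identities gives $(H-z)S=1+K$, so that $R=S-RK$. Differentiation in $z$ yields
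\begin{equation}\label{par}
R^2=\partial_zS-R^2K-R\,\partial_zK.
\end{equation}

In the region \eqref{W1}, the distance from $z$ to $[0,\infty)$ is at least $\abs{\sqrt z}\,\Im\sqrt z\geq ck$. So for large $E$ we have $\norm R\leq1$ and, by \eqref{dos}, $\norm R_2\leq Ck^{1/2}$. By \eqref{Gbound}, $\norm K_2+\norm{\partial_zK}_2\leq Ck^{-10}$. Thus the last two terms of \eqref{par} are $O(k^{-9})$ in $\M_1$.

It follows that $\partial_zS\in\M_1$. Its kernel is continuous, so $\T((\partial_zS)U_m)$ is the mean value over $\Omega$ of
$$
(\partial_zS)(x,x+m)\,e^{\frac i2\bar b(m,x)}=e^{i\Phi_m(x)}\sum_{n=0}^{10}h_n(x,x+m)\,G_{n+1}(\abs m;z).
$$
The term $n=0$ gives $c_mG_1(\abs m;z)$. The other terms are estimated by \eqref{Gbound}, and \eqref{W1} follows. \qed

\textbf{2. Bessel's equation for $\tau$.}
The next lemma lets us approach the real axis without constructing a parametrix there.

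\begin{lemma}\label{l.ode}
For $z\notin\R$,
\begin{equation}\label{ode}
4z\tau''+(12-2d)\tau'+\abs m^2\tau=-8s',
\end{equation}
where, with $R=R(z)$ and $Z_j=[D_j,R]=RF_jR$,
$$
s(z)=\sum_j\T(RZ_j^2U_m)-\T(R^2VRU_m).
$$
For large $E$ and $1\leq\abs\eta\leq k$, one has $\abs{s'(E+i\eta)}\leq Ck^d\abs\eta^{-5}$.
\end{lemma}

\begin{proof}
By \eqref{Rtheta},
$$
\Delta_\theta R_\theta|_{\theta=0}=-2dR^2+8\sum_jRD_jRD_jR.
$$
The right side is an analytic function of $z$ with values in $\M_1$, because $D_jRD_j$ is bounded. Apply $\Delta_\theta$ to \eqref{boost} with $X=R^2=\partial_zR$. This gives
\begin{equation}\label{ode0}
-\abs m^2\tau=\partial_z\Bigl(-2d\tau+8\sum_j\T(RD_jRD_jRU_m)\Bigr).
\end{equation}

Fix $j$, and put $X=D_jR$, $Y=RD_j$. These operators lie in $\M_4$, since $(H+C)^{-1/2}\in\M_4$ and $D_j(H+C)^{-1/2}$ is bounded for large $C$. We have $Z_j=X-Y$ and $RX=YR$. As $U_m$ is central,
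$$
\T(RXYU_m)=\T(YRYU_m)=\T(RY^2U_m).
$$
So two of the four terms in the expansion of $\T(RZ_j^2U_m)$ cancel, leaving
$$
\T(RZ_j^2U_m)=\T(RD_jRD_jRU_m)-\T(R^2D_j^2RU_m).
$$
Sum over $j$, and use $\sum_jD_j^2R=1+zR-VR$ and $\tau'=2\T(R^3U_m)$. We obtain
$$
\sum_j\T(RD_jRD_jRU_m)=\tau+\tfrac12z\tau'+s.
$$
Together with \eqref{ode0}, this is \eqref{ode}.

Let $\abs{z-E}\leq2k$ and $t=\abs{\Im z}\geq1/2$. By \eqref{Rbounds},
$$
\norm{Z_j}_2^2\leq\norm R_2^2\norm{F_jR}^2\leq Ck^dt^{-3}.
$$
Hence $\abs{s(z)}\leq Ck^dt^{-4}+Ck^{d-2}t^{-2}\leq Ck^dt^{-4}$. Cauchy's formula on the disc of radius $\abs\eta/2$ about $E+i\eta$ gives the bound for $s'$.
\end{proof}

\textbf{3. Proof of \eqref{W2}.}
For $A=0$ and $V=0$ we have $s=0$ and $\tau=G_1(\abs m;\cdot)$. So $G_1(\abs m;\cdot)$ solves the homogeneous equation, and $W$ satisfies \eqref{ode}. Put $w(t)=W(E\pm ikt)$ for $1/k\leq t\leq1$. Then
$$
w''+p_1w'+p_0w=O(k^{d-5}t^{-5}),
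$$
where $p_0$ and $p_1$ are bounded uniformly in $E$. By \eqref{W1} and Cauchy's formula on the disc of radius $k/4$ about $E\pm ik$,
$$
\abs{w(1)}+\abs{w'(1)}\leq Ck^{(d-7)/2}.
$$
The solution of the homogeneous equation with value $0$ and derivative $1$ at a point $t'$ is $O(\abs{t-t'})$. Variation of constants therefore gives
$$
\abs{w(t)}\leq Ck^{(d-7)/2}+Ck^{d-5}\int_t^1(t'-t)\,(t')^{-5}dt'\leq Ck^{(d-7)/2}+Ck^{d-5}t^{-3}.
$$
This is \eqref{W2}, and Lemma~\ref{l.W} is proved. \qed

\section{Averaging of the periodic field in dimension three}\label{s.aver}

In this section $d=3$ and $R=R(z)$, where $z=E+\zeta$ and $\zeta\notin\R$ is fixed. By \eqref{Rbounds},
$$
\norm R\leq C,\qquad\norm R_2\leq Ck^{1/2},\qquad\norm{D_jR}+\norm{RD_j}+\norm{RF_j}\leq Ck.
$$
For $v\in\R^3\setminus\{0\}$ and $0<\beta<1$ put
$$
Q=(v\cdot D+i\beta k)^{-1}\in\M,\qquad\norm Q\leq(\beta k)^{-1}.
$$
We let $k\to\infty$ first and $\beta\to0$ afterwards. Constants depend on $\beta$ only where a subscript says so.

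The first lemma says that few states of energy near $E$ move almost orthogonally to $v$.

\begin{lemma}\label{l.Q}
If $\beta k$ is sufficiently large, then $\norm{QR}_2\leq C(\beta k)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty$ be real and equal to $1$ on $\Omega$. From $\chi Q=Q\chi+Q[v\cdot D,\chi]Q$ we get
$$
\norm{QR}_2\leq C\norm{\chi QR}_{S_2}\leq C\norm{Q\chi R}_{S_2}+C(\beta k)^{-1}\norm{QR}_2.
$$
The last term can be absorbed in the left side. To estimate $\norm{Q\chi R}_{S_2}$, pass to a smooth gauge in which $v\cdot A=0$. Then $Q=q(-i\nabla)$ with $q(\xi)=(v\cdot\xi+i\beta k)^{-1}$, and \eqref{HS} applies.

The integral of $((\abs\xi^2-E)^2+k^2)^{-1}$ over any plane orthogonal to $v$ is at most $\pi^2/k$. The integral of $\abs q^2$ along the direction $v$ is $C/(\beta k)$. Hence $\norm{Q\chi R}_{S_2}^2\leq C/(\beta k)$.
\end{proof}

The second lemma is the counterpart of the shrinking of the eigenvalue clusters in \cite{KP}.

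\begin{lemma}\label{l.aver}
If $f$ is a smooth periodic function with mean zero, then $\norm{RfR}_2=o(k^{1/2})$.
\end{lemma}

\begin{proof}
Since $\norm{RfR}_2\leq Ck^{1/2}\norm f_{L^\infty}$, it suffices to treat a single harmonic $f=e^{iv\cdot x}$ with $v\neq0$. We have $[H,f]=f(2v\cdot D+\abs v^2)$ and $1=(v\cdot D)Q+i\beta kQ$. Thus
\begin{equation}\label{split}
2RfR=R[H,f]QR+(2i\beta k-\abs v^2)RfQR.
\end{equation}
By Lemma~\ref{l.Q}, the second term is at most $C(\beta k)^{1/2}$ in $\M_2$. The first term equals
$$
fQR-RfQ-Rf[H,Q]R,\qquad\text{where }[H,Q]=-Q(v\cdot F)Q.
$$
Now $D_jQ=QD_j+Q[v\cdot D,D_j]Q$, and $[v\cdot D,D_j]$ is bounded. So $\norm{D_jQR}=O_\beta(1)$, and hence $\norm{[H,Q]R}=O_\beta(k^{-1})$. The first term in \eqref{split} is therefore $O_\beta(k^{-1/2})$ in $\M_2$. We conclude that
$$
\limsup_{k\to\infty}k^{-1/2}\norm{RfR}_2\leq C\beta^{1/2},
$$
and $\beta$ is arbitrary.
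\end{proof}

\begin{proof}[Proof of Lemma \ref{l.R3}]
Choose a unit vector $v$ with $\bar b(v,\cdot)=0$, which is possible as $d$ is odd. Let $p=v\cdot D$ and $Q=(p+i\beta k)^{-1}$.

1. We first show that $p$ is almost conserved:
\begin{equation}\label{cons}
\norm{R[p,R]}_2=o(k^{3/2}).
\end{equation}
We have $[H,p]=\sum_jD_jf_j+f_0$, where $f_0$ is bounded and $f_j=2i\sum_lb_{jl}v_l$. By the choice of $v$, the functions $f_j$, $j\geq1$, have mean zero. Next, $R^2D_j=(RD_j-R^2F_j)R$, and the operator in brackets has norm $O(k)$. Therefore
$$
\norm{R[p,R]}_2=\norm{R^2[H,p]R}_2\leq Ck\sum_{j\geq1}\norm{Rf_jR}_2+Ck^{1/2}.
$$
So \eqref{cons} follows from Lemma~\ref{l.aver}.

2. Differentiate \eqref{boost}, with $X=R^2Q$ and $n$ in place of $m$, at $\theta=0$ in the direction $v$. The derivatives of $R_\theta$ and $Q_\theta$ are $-2RpR$ and $-Q^2$. This gives
$$
-2\T\bigl((RpR^2+R^2pR)QU_n\bigr)=\T(R^2Q^2U_n)+i(v\cdot n)\T(R^2QU_n)=O_\beta(1).
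$$
On the left side, substitute
$$
RpR^2+R^2pR=2R^3p+R[p,R]R+2R^2[p,R].
$$
By \eqref{cons}, the last two terms are $o(k^2)$ in $\M_1$. After multiplication by $Q$ they contribute $o(k)$ for fixed $\beta$. Since $pQ=1-i\beta kQ$, we arrive at
$$
\T(R^3U_n)=i\beta k\,\T(R^3QU_n)+o_\beta(k).
$$
By cyclicity and Lemma~\ref{l.Q},
$$
\beta k\,\abs{\T(R^3QU_n)}\leq\beta k\,\norm{R^2}_2\norm{QR}_2\leq C\beta^{1/2}k.
$$
Letting $k\to\infty$ and then $\beta\to0$ proves the lemma.
\end{proof}

\end{document}
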